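\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{definition}{Definition}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}

\title{The bilinear Hardy--Littlewood function and Furstenberg averages near $(L^1,L^1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be an ergodic transformation of a non-atomic probability space. Assani and Buczolich proved that $\sup_n f(T^nx)g(T^{2n}x)/n$ need not be a.e.\ finite for $f,g\in L^1$. We show that it is a.e.\ finite for all $f\in L(\log\log L)^a$ and $g\in L(\log\log L)^b$ if and only if $a+b\ge1$. The Furstenberg averages and the bilinear Hardy--Littlewood function blow up even on $L\log^aL\times L\log^bL$ when $a+b<1$. In the other direction, we prove that the bilinear Hardy--Littlewood function maps $L^p\times L^q$ into $L^r$, $\frac1r=\frac1p+\frac1q$, for all $p,q>1$. This removes the restriction $r>2/3$ from Lacey's theorem, and shows that the Furstenberg averages converge a.e.\ for all $p,q>1$.
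\end{abstract}

\section{Introduction}

For $\gamma\in\R\setminus\{0,1\}$, Calder\'on's bilinear maximal function is
$$M_\gamma(f,g)(x)=\sup_{t>0}\frac1{2t}\int_{-t}^t|f(x+\gamma s)g(x+s)|\,ds .$$
We write $M^*=M_{1/2}$ for the operator associated with the pattern $x+s$, $x+2s$. Assani and Buczolich \cite{AB} found $f,g\in L^1$ for which $M^*(f,g)$ is not a.e.\ finite. Our aim is to find out how far from $(L^1,L^1)$ this failure reaches. For $a\ge0$ we denote by $L\log^aL$ and $L(\log\log L)^a$ the classes given by $\int|f|\,w(|f|)^a<\infty$, with $w(t)=\log(e+t)$ and $w(t)=\log\log(e^e+t)$, respectively.

\begin{theorem}\label{thM}
{\rm(i)} If $a,b\ge0$ and $a+b<1$, then there are $f\in L\log^aL(\R)$ and $g\in L\log^bL(\R)$ with $M^*(f,g)=\infty$ a.e.

{\rm(ii)} If $\gamma\ne0,1$, $1<p,q\le\infty$ and $\frac1r=\frac1p+\frac1q$, then
$$\|M_\gamma(f,g)\|_r\le C_{\gamma,p,q}\|f\|_p\|g\|_q .$$
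\end{theorem}

Lacey \cite{L} proved (ii) for $r>2/3$, and the range $1/2<r\le2/3$ is new. He also showed that the time-frequency model sums behind his proof are unbounded for $r<2/3$. For the related bilinear Hilbert transform, weak type bounds at $r=2/3$ were obtained recently by Di Plinio and by Hu, see \cite{Hu}. On the negative side, Alves and Grafakos \cite{AG} developed the construction of \cite{AB} to show that neither operator is of restricted weak type $(1,1,1/2)$.

Now let $(X,\mathcal B,\mu,T)$ be a measure preserving system with $\mu(X)=1$. The Furstenberg averages \cite{F} and the maximal function of their tail are
$$\mathcal M_N(f,g)(x)=\frac1N\sum_{n=1}^Nf(T^nx)g(T^{2n}x),\qquad
R^*(f,g)(x)=\sup_{n\ge1}\frac{|f(T^nx)g(T^{2n}x)|}{n}.$$
The main theorem of \cite{AB} says that in every ergodic non-atomic system $R^*$ fails to be a.e.\ finite on $L^1\times L^1$. The same authors proved that it is a.e.\ finite on $L^p\times L^1$ for $p>1$ \cite{AB2}, and on $L\log^cL\times L^1$ for $c>4$ \cite{AB3}. The next theorem closes the gap between these results.

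\begin{theorem}\label{thR}
Let the system be ergodic and non-atomic, and let $a,b\ge0$.

{\rm(i)} If $a+b<1$, then there are non-negative $f\in L(\log\log L)^a$ and $g\in L(\log\log L)^b$ with $R^*(f,g)=\infty$ a.e.

{\rm(ii)} If $a+b\ge1$, then $f(T^nx)g(T^{2n}x)/n\to0$ a.e.\ for all $f\in L(\log\log L)^a$ and $g\in L(\log\log L)^b$.
\end{theorem}

The case $a=b=0$ contains the theorem of \cite{AB}. There the divergence of the averages is deduced from that of the tail. In fact the averages diverge on much smaller classes.

\begin{theorem}\label{thF}
{\rm(i)} Let the system be ergodic and non-atomic. If $a,b\ge0$ and $a+b<1$, then there are non-negative $f\in L\log^aL$ and $g\in L\log^bL$ with $\limsup_N\mathcal M_N(f,g)=\infty$ a.e.

{\rm(ii)} In any system, if $f\in L^p$, $g\in L^q$, $1<p,q<\infty$ and $\frac1r=\frac1p+\frac1q$, then $\|\sup_N|\mathcal M_N(f,g)|\|_r\le C_{p,q}\|f\|_p\|g\|_q$, and $\mathcal M_N(f,g)$ converges a.e.
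\end{theorem}

Bourgain \cite{B} proved that $\mathcal M_N(f,g)$ converges a.e.\ for bounded $f$ and $g$, and we will use this theorem. Lacey's inequality extends it to $\frac1p+\frac1q<\frac32$, see \cite{DTT}. The range $\frac1p+\frac1q<2$ was announced in the preprint arXiv:0712.0393. The argument there estimates a union of level sets of dyadic pieces, which controls the tail but not the averages, and the published paper \cite{AB2} concerns the tail.

Thus, among the pairs $(L^p,L^p)$ with $p\ge1$, the pair of \cite{AB} is the only bad one. We do not decide the pairs $(L^1,L^q)$, $1<q<\infty$, or the exact Orlicz threshold for the averages. Our upper bounds use positivity and do not apply to the bilinear Hilbert transform.

We get past $r=2/3$ by using additive combinatorics, namely the sifting argument of Kelley and Meka \cite{KM} (see also \cite{BS}) and the sampling argument of Croot and Sisask \cite{CS}. We prove the versions we need. Other borrowed ideas are credited where they occur.

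We use the following notation. We write $A\ls B$ for $A\le CB$, $e_\xi(x)=e^{2\pi i\xi x}$, $\widetilde F(x)=F(-x)$, $\av F_U=|U|^{-1}\int_UF$ and $m_U=\one_U/|U|$. The uncentered Hardy--Littlewood maximal operator is denoted by $M$. Dyadic intervals are half-open.

\section{Main Results}

The counterexamples come from the following statement about stationary processes.

\begin{theorem}\label{thP}
There are constants $c,C>0$ such that, for every large $n$, each of the following holds for some $N$ and some stationary process $(F_k,G_k)_{k\in\Z}$ with $F_k,G_k\ge0$ and $\mathbb EF_0=\mathbb EG_0=1$.

{\rm(a)} $F_k,G_k\le\exp\exp(Cn)$, and with probability at least $1-2/n$,
$$\max_{1\le t\le N}\frac{F_tG_{2t}}t\ge\frac{cn}{\log n}.$$

{\rm(b)} $F_k,G_k\le n^n$, and with probability at least $1-2/n$,
$$\max_{1\le N'\le N}\frac1{N'}\sum_{t=1}^{N'}F_tG_{2t}\ge\frac{cn}{\log n}.$$
\end{theorem}

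The $L^p$ bounds come from a level set estimate.

\begin{theorem}\label{thL}
Let $\gamma\ne0,1$ and $\epsilon>0$. If $f,g:\R\to[0,1]$ are integrable and $0<\lambda<1$, then
$$|\{M_\gamma(f,g)>\lambda\}|\le C_{\gamma,\epsilon}\,\lambda^{-\frac12-\epsilon}\big(\|f\|_1\|g\|_1\big)^{1/2}.$$
\end{theorem}

The work is divided into five steps. STEP 1 proves Theorem \ref{thP}, and STEP 2 proves Theorem \ref{thR}(ii). STEPS 3--5 are independent of these and prove Theorem \ref{thL}. The remaining statements of the Introduction are derived in Section \ref{derive}.

\subsection{STEP 1: The two processes\\ SUBSTEP 1a: The process for the tail}

Let $l$ run over the integers with $n<l\le2n$, and put
$$\lambda=\frac n{8\log n},\qquad K=8^{2n+1},\qquad k_l=2K+\tfrac128^l .$$
For $y\in\Z$ let $\varepsilon_l(y)\in\{0,1\}$ be the parity of $\lfloor y/2^{k_l}\rfloor$. The function $s(y)=\sum_l8^l\varepsilon_l(y)$ is periodic and takes values in $[0,K)$.

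Choose $x$ uniformly modulo $2^{k_{2n}+1}$. Given $x$, let all the $F_k$ and $G_k$ be independent, with
$$F_k\in\{0,\lambda2^{K+s(x+k)}\},\qquad G_k\in\{0,2^{K-s(x+k)}\},$$
where the probability of the non-zero value is its reciprocal. This process is stationary, has mean one, and is bounded by $\lambda2^{2K}\le\exp\exp(Cn)$.

Fix $x$ and $l$. As $y=x+t$ runs through the residues modulo $2^{k_l+1}$ with $\varepsilon_l(y)=1$, the point $x+2t=2y-x$ runs once through the residues with the parity of $x$. Hence exactly $2^{k_l-1}$ residue classes of $t$ satisfy
$$\varepsilon_l(x+t)=1,\qquad \varepsilon_l(x+2t)=0 .$$
On each of these classes the number
$$m=\sum_{l'\le l}8^{l'}\big(\varepsilon_{l'}(x+t)-\varepsilon_{l'}(x+2t)\big)$$
is constant, and $|m-8^l|<8^l/7$. From the class we select its $2^{2K+m-k_l-2}$ elements in $(2^{2K+m-1},2^{2K+m}]$. No $t$ is selected for two values of $l$.

Call $x$ good if, for each $l<2n$, the points $x$ and $x+2^{2K+2\cdot8^l}$ lie in the same dyadic interval of length $2^{k_{l+1}}$. This fails with probability at most $\sum_l2^{-2\cdot8^l}\le1/n$.

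Let $x$ be good and let $t$ be selected for $l$. Then $\varepsilon_{l'}(x+t)=\varepsilon_{l'}(x+2t)$ for $l'>l$, so $s(x+t)-s(x+2t)=m$. Therefore
$$F_tG_{2t}=\lambda2^{2K+m}\ge\lambda t$$
with conditional probability $\lambda^{-1}2^{-2K-m}$. Given $x$, these events are independent for different $t$. Their probabilities add up to $n/(8\lambda)=\log n$, so the probability that none occurs is at most $1/n$. This proves (a).

\subsection{SUBSTEP 1b: The process for the averages}

Now put $\lambda=n/\log n$. For $(u,v,w)\in\mathbb T^3$ define
$$(f_0,g_0)(u,v,w)=\begin{cases}\big(\lambda\one_{[0,1/\lambda)}(w-u),\ 1\big),&v\in[0,\frac12),\\[2pt]
\big(1,\ \frac\lambda3\one_{[0,3/\lambda)}(w)\big),&v\in[\frac12,1).\end{cases}$$
On $\Omega=(\mathbb T^3)^n$ let $f=\prod_{l=1}^nf_0(u_l,v_l,w_l)$ and $g=\prod_{l=1}^ng_0(u_l,v_l,w_l)$. Both have mean one and are bounded by $n^n$. Consider the subtori $H_1\supset\dots\supset H_n$ and the functions $B_i$ given by
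$$H_i=\{u_l=0\text{ for }l\le i,\ v_l=0\text{ for }l<i\},\qquad
B_i(\omega)=\int_{H_i}f(\omega+\tau)g(\omega+2\tau)\,d\tau .$$

The integral is a product of $n$ factors. For $l<i$ the coordinate $v_l$ is frozen, so one of $f_0,g_0$ equals $1$ and the other has mean one in $w_l$. The factor is then $1$. For $l>i$, integration in $u_l$ replaces $f_0$ by $1$, and the factor is again $1$.

For $l=i$, we have $v_i+\tau\in[0,\frac12)$ and $v_i+2\tau\in[\frac12,1)$ for one quarter of all $\tau\in\mathbb T$. Suppose that $2u_i-w_i\in[0,1/\lambda)$. Then $w_i+\tau-u_i\in[0,1/\lambda)$ implies $w_i+2\tau\in[0,3/\lambda)$, and so $B_i(\omega)\ge\lambda/12$. These conditions on $\omega$ are independent for different $i$. Hence $\max_iB_i\ge\lambda/12$ outside a set of measure $(1-1/\lambda)^n\le1/n$.

Put $A^\theta_N(\omega)=\frac1N\sum_{t=1}^Nf(\omega+t\theta)g(\omega+2t\theta)$. By downward induction on $i$ we find $\theta\in H_i$ and $N_i,\dots,N_n$ such that
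$$\|A^\theta_{N_l}-B_l\|_1<n^{-2}\qquad(i\le l\le n).$$
Indeed, $\tau\mapsto f(\cdot+\tau)g(\cdot+2\tau)$ is continuous from $\Omega$ to $L^1(\Omega)$. So the conditions with $l>i$ define an open subset of $H_i$, which is non-empty by induction. It contains a topological generator $\theta$ of $H_i$, and Weyl's equidistribution theorem provides $N_i$.

Take the $\theta$ obtained for $i=1$. Then $\max_l|A^\theta_{N_l}-B_l|\le1$ outside a set of measure $1/n$. Thus $F_k=f(\omega+k\theta)$ and $G_k=g(\omega+k\theta)$ satisfy (b), and Theorem \ref{thP} is proved.\qed

\subsection{STEP 2: The tail when $a+b\ge1$}

The double logarithm comes from adding weak type estimates, as in the work of Demeter and Quas \cite{DQ} on the counting problem.

Passing to the two-sided extension of the process $(f\circ T^n,g\circ T^n)$, we may assume that $T$ is invertible. We may also assume $f,g\ge3$. Our classes are invariant under multiplication by constants. So it suffices to show that, for a.e.\ $x$, only finitely many $n$ satisfy $f(T^nx)g(T^{2n}x)\ge n$.

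For $i\ge2$ let $F_i=\{2^{i-1}<f\le2^i\}$ and $G_i=\{2^{i-1}<g\le2^i\}$. The functions
$$f^\sharp=\sum_i(\log i)^af\one_{F_i},\qquad g^\sharp=\sum_j(\log j)^bg\one_{G_j}$$
are integrable. Let $M_T$ be the ergodic maximal operator over all intervals of integers containing $0$, and put $\Gamma=\{M_T(f^\sharp+g^\sharp)\le A\}$. Since $\mu(\Gamma)\to1$ as $A\to\infty$, by the Borel--Cantelli lemma it is enough to prove, for each large $A$, that
\begin{equation}\label{BC}
\sum_{i,j}\ \sum_{1\le n\le2^{i+j}}\mu(\Gamma\cap T^{-n}F_i\cap T^{-2n}G_j)<\infty .
\end{equation}
In this step constants may depend on $A$, $a$ and $b$.

Consider first the terms with $i\le j$. Let $h_i=\min(1,M_T(f\one_{F_i}))$. Integrating the weak type $(1,1)$ inequality over the levels between $i^{-2}$ and $1$ gives $\|h_i\|_1\ls i^{-2}+\|f\one_{F_i}\|_1\log i$. Since $1-b\le a$, the function $h=\sum_i(\log i)^{-b}h_i$ is integrable.

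Put $d(z)=\min\{|k|:T^kz\in\Gamma\}$, which is finite a.e. For $z\in G_j$ let
$$N_i(z)=\#\{1\le n\le2^{i+j}:\ T^{-n}z\in F_i,\ T^{-2n}z\in\Gamma\}.$$
If $N_i(z)\ne0$, then $d(z)\le2^{i+j+1}$. Hence $N_i(z)\ls2^jM_T(f\one_{F_i})(T^kz)$ whenever $|k|\le d(z)$. One of these points $T^kz$ lies in $\Gamma$, so also $N_i(z)\ls2^j$. Thus $N_i(z)\ls2^jh_i(T^kz)$ for all $|k|\le d(z)$. As $2^j\ls g^\sharp(z)(\log i)^{-b}$ for $i\le j$, our part of \eqref{BC} is
$$\sum_j\int_{G_j}\sum_{i\le j}N_i\,d\mu\ls\int\frac{g^\sharp(z)}{1+d(z)}\sum_{|k|\le d(z)/2}h(T^kz)\,d\mu(z).$$
Substitute $z'=T^kz$. Then $|k|\le d(z)/2\le d(z')\le3d(z)/2$, so the last integral is at most a constant times
$$\int\frac{h(z')}{1+d(z')}\sum_{|k|\le d(z')}g^\sharp(T^{-k}z')\,d\mu(z')\ls\int h\,d\mu<\infty .$$
Here we used that the orbit segment in the sum meets $\Gamma$.

For $j<i$ we fix $y\in F_i$ and count the $n\le2^{i+j}$ with $T^ny\in G_j$ and $T^{-n}y\in\Gamma$. The same argument applies with $(f,a)$ and $(g,b)$ interchanged. This proves Theorem \ref{thR}(ii).\qed

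\subsection{STEP 3: Reduction to a thin family of intervals\\ SUBSTEP 3a: Local averages}

{\it The plan for Theorem \ref{thL}.} In STEP 3 we show that, up to an error $\delta$, only about $\delta^{-14}$ scales matter at a typical point. In STEP 4 we work at one scale and replace $f$ by a combination of indicators of structured sets, which we call blocks. The errors are so small that they can be added over all the remaining scales. In STEP 5 we estimate the maximal function of a block and conclude.

From now on constants may depend on $\gamma$. Since $M_\gamma(f,g)=M_{1/\gamma}(g,f)$, we assume $|\gamma|\le1$. Let $\phi(t)=4(1-4|t|)_+$. Then $\widehat\phi\in L^1$, $|\widehat\phi(u)|\ls u^{-2}$ and $|1-\widehat\phi(u)|\ls u^2$. For a dyadic interval $Q$, let $Q^\circ$ be the union of its two middle quarters, and put
$$A_Q(F,G)(x)=\one_{Q^\circ}(x)\int F(x+\gamma|Q|t)\,G(x+|Q|t)\,\phi(t)\,dt .$$
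This depends only on the restrictions of $F$ and $G$ to $Q$. With $u_Q(F)=\sup_\xi|\av{Fe_{-\xi}}_Q|$ we have
\begin{gather}
\|A_Q(F,G)\|_2^2+\|A_Q(G,F)\|_2^2\ls u_Q(F)^2\int_Q|G|^2,\label{L2}\\
\|A_Q(F,e_\xi)\|_\infty+\|A_Q(e_\xi,F)\|_\infty\ls u_Q(F).\label{Linf}
\end{gather}
To see this, take $Q=[0,1)$, restrict $F$ and $G$ to $Q$, and write $\phi=\int\widehat\phi(\eta)e_\eta\,d\eta$. The Fourier transform of $x\mapsto\int F(x+\gamma t)G(x+t)e_\eta(t)\,dt$ is
$$\frac1{1-\gamma}\,\widehat F\Big(\frac{\zeta+\eta}{1-\gamma}\Big)\,\widehat G\Big(-\frac{\gamma\zeta+\eta}{1-\gamma}\Big),$$
so Plancherel's theorem gives \eqref{L2}. If one function is an exponential, then the integral in $t$ is a bounded multiple of a value of the Fourier transform of the other. This gives \eqref{Linf}.

Let $\cD$ be the set of dyadic subintervals of $[0,1)$ of length at least $2^{-n_0}$. No constant will depend on $n_0$. A family $\cS\subset\cD$ is {\it $N$-Carleson} if $\sum_{S\in\cS,\,S\subset R}|S|\le N|R|$ for every $R\in\cD$.

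\begin{lemma}\label{thin}
Let $|f|,|g|\le1$ and $0<\delta\le\frac12$. There is a $C\delta^{-14}$-Carleson family $\cS\subset\cD$ such that, outside a set of measure $C\delta$,
$$\max_{Q\in\cD}|A_Q(f,g)|\le\max_{S\in\cS}|A_S(f,g)|+C\delta .$$
\end{lemma}

The proof takes the next three substeps. As in \cite{B}, its starting point is that only a few frequencies can carry large local Fourier coefficients.

\subsection{SUBSTEP 3b: The polynomials $f_Q^m$ and $g_Q^m$}

For $m\ge1$ let $\sigma_m=2^{-10m}$. We define trigonometric polynomials $f^m_Q$, $Q\in\cD$, from the top down. At $Q$ we start with the polynomial $P$ of its parent, or with $P=0$ if $Q=[0,1)$. As long as $|\av{(f-P)e_{-\xi}}_Q|>\sigma_m$ for some $\xi\in\R$, we add to $P$ a {\it term} $ce_\xi$, where $c$ has modulus $\sigma_m$ and the argument of that coefficient. Terms added at different moments are regarded as different.

Each addition lowers $\av{|f-P|^2}_Q$ by at least $\sigma_m^2$. So the procedure stops, at a polynomial $f_Q^m$ with $u_Q(f-f_Q^m)\le\sigma_m$. The {\it potential}
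$$\Pi(Q)=\av{|f-f_Q^m|^2}_Q+\sigma_m^2\cdot\#\{\text{terms of }f^m_Q\}$$
is at most $1$ for $Q=[0,1)$, and its mean over the two children of $Q$ is at most $\Pi(Q)$. Therefore
\begin{equation}\label{pot}
\sum|Q|\,\Pi(Q)\le1\quad\text{for every disjoint family of intervals }Q\in\cD .
\end{equation}
Define $g_Q^m$ in the same way, and put $b_Q^m=A_Q(f_Q^m,g_Q^m)$. By \eqref{L2},
\begin{equation}\label{err}
\|A_Q(f,g)-b_Q^m\|_2^2\ls\sigma_m^2\Big(|Q|+\int_Q|f-f_Q^m|^2\Big).
\end{equation}
In particular, $b^m_Q\to A_Q(f,g)$ in $L^2$ as $m\to\infty$.

Fix $m$ and put $K=2^m$. Call $Q$ {\it good} if the potentials of the four families $f^m,f^{m+1},g^m,g^{m+1}$ are at most $K$ at $Q$ and at all its ancestors. By \eqref{pot}, the other intervals cover a set of measure at most $4/K$.

Let $\cA_Q$ be the set of all terms of the four polynomials at $Q$. It grows as $Q$ shrinks, and $\#\cA_Q\ls K^{21}$ for good $Q$. The {\it position} of a term $ce_\xi$ is $\gamma\xi$ if it comes from $f$, and $-\xi$ if it comes from $g$. For $x\in Q^\circ$,
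\begin{equation}\label{pair}
A_Q(e_\xi,e_\eta)(x)=e_{\xi+\eta}(x)\,\widehat\phi(|Q|d),
\end{equation}
where $d=|\gamma\xi+\eta|$ is the distance between the two positions.

\subsection{SUBSTEP 3c: Classes of intervals on which $b_Q^m$ is stable}

Let $\Lambda=K^{12}$. For $\tau\in\cA_Q$ let $n_Q(\tau,s)$ be the number of terms in $\cA_Q$ whose position is within distance $s$ of that of $\tau$. Let $Z_Q$ consist of the terms added at $Q$ and of those $\tau\in\cA_Q$ for which
\begin{equation}\label{dbl}
n_Q\Big(\tau,\frac{2\Lambda}{|Q|}\Big)\ge2\,n_Q\Big(\tau,\frac1{4\Lambda|Q|}\Big).
\end{equation}
We claim that
\begin{equation}\label{cover}
\text{of two terms of $\cA_Q$ at a distance in }\Big[\frac1{\Lambda|Q|},\frac\Lambda{|Q|}\Big],\text{ at least one is in }Z_Q .
\end{equation}
Indeed, their small neighborhoods are disjoint, and both lie in the large neighborhood of either term. So the term whose small neighborhood has the smaller count satisfies \eqref{dbl}.

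Let $Q$ be good and $\tau\in\cA_Q$. Suppose that \eqref{dbl} holds at $R\supset Q$, and that $Q\subset R'\subset R$ with $|R'|\le|R|/(8\Lambda^2)$. Then
$$n_{R'}\Big(\tau,\frac1{4\Lambda|R'|}\Big)\ge2\,n_R\Big(\tau,\frac1{4\Lambda|R|}\Big).$$
These counts lie between $1$ and $CK^{21}$. Hence $\tau\in Z_R$ for only $O(\log\Lambda\cdot\log K)=O(m^2)$ intervals $R\supset Q$, and
$$t(Q):=\sum_{R\in\cD,\ R\supset Q}\#Z_R\ls m^2K^{21}.$$
We divide the good intervals into {\it classes} according to the value of $\lfloor t(Q)/K^9\rfloor$. There are $O(K^{14})$ classes. An interval lying between two members of a class belongs to that class.

We show that if $Q\subset S$ are in the same class, then
\begin{equation}\label{stab}
|b_Q^k(x)-b_S^k(x)|\ls1/K\qquad(x\in Q^\circ\cap S^\circ,\ k=m,m+1).
\end{equation}
Assume $Q\neq S$, and let $Z$ be the union of the $Z_R$ with $Q\subset R\subsetneq S$. Then $\#Z\le t(Q)-t(S)<K^9$. Deleting the terms in $Z$ from $f_Q^k$ or from $f_S^k$ leaves the same polynomial $P$. Similarly, $g^k_Q$ and $g^k_S$ leave the same polynomial $P'$. For $R\in\{Q,S\}$,
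$$b_R^k-A_R(P,P')=A_R(f_R^k-P,g_R^k)+A_R(f_R^k,g_R^k-P')-A_R(f_R^k-P,g_R^k-P').$$
Since $u_R(f_R^k),u_R(g_R^k)\le2$ and $\sigma_m\#Z\le1/K$, this is $O(1/K)$ by \eqref{Linf} and \eqref{pair}.

By \eqref{cover}, the distance $d$ between a term of $P$ and a term of $P'$ satisfies $|S|d<2/\Lambda$ or $|Q|d>\Lambda$. In both cases $|\widehat\phi(|S|d)-\widehat\phi(|Q|d)|\ls\Lambda^{-2}$. So \eqref{pair} gives
$$|A_Q(P,P')(x)-A_S(P,P')(x)|\ls(K^{21}\sigma_m)^2\Lambda^{-2}=K^{-2},$$
and \eqref{stab} follows.

\subsection{SUBSTEP 3d: Conclusion of the proof of Lemma \ref{thin}}

Let $\cS_m$ consist of the good intervals which share an endpoint with the maximal member of their class containing them. The maximal members of a class are disjoint, so each class contributes a $3$-Carleson family. Thus $\cS_m$ is $CK^{14}$-Carleson.

Let $Q$ be good and $x\in Q^\circ$. Let $S\supset Q$ be the largest member of its class with $x\in S^\circ$. Then $x$ lies in an outer quarter of every larger member of the class containing it. These quarters must all be on the same side, so $S\in\cS_m$. Also, by \eqref{err},
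$$\sum_{S\in\cS_m}\ \sum_{k=m}^{m+1}\|A_S(f,g)-b_S^k\|_2^2\ls K^{-20}\cdot K\cdot K^{14}=K^{-5}.$$
By Chebyshev's inequality and \eqref{stab}, there is a set $X_m$ with $|X_m|\ls2^{-m}$ and the following property. If $x\notin X_m$, $Q\in\cD$ and $x\in Q^\circ$, then for some $S\in\cS_m$
$$|b_Q^k(x)-A_S(f,g)(x)|\ls2^{-m}\qquad(k=m,m+1).$$
In particular $|b_Q^m(x)-b_Q^{m+1}(x)|\ls2^{-m}$.

Choose $m_0$ with $\delta/2<2^{-m_0}\le\delta$. Adding over $m\ge m_0$, we get $|A_Q(f,g)-b_Q^{m_0}|\ls\delta$ a.e.\ outside $\bigcup_{m\ge m_0}X_m$, for every $Q\in\cD$. So $\cS=\cS_{m_0}$ has the required properties.\qed

\subsection{STEP 4: Estimates at one scale\\ SUBSTEP 4a: Gauges and blocks}

The following notions play the role of Bourgain's regular Bohr sets \cite{B2}.

\begin{definition}
Let $\ell>0$ and $D\ge1$. A {\it gauge of type $(\ell,D)$} is a continuous, even, subadditive function $\psi$ on $\R$ with $\psi(0)=0$, $\psi(t)\ge|t|/\ell$, and the following property. For $0<s\le1$, every interval of length $\ell$ can be partitioned into at most $e^{D/s^2}$ {\it $s$-cells}, that is, Borel sets $P$ with $\psi\le s$ on $P-P$. We write $B_s=\{\psi\le s\}$.

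An {\it $(\ell,D)$-block} is a non-empty compact set $U$ of diameter at most $\ell$ such that $|U+B_1|\le3|U|$ for some gauge of type $(\ell,D)$. For $F\ge0$ put
$$[F]_{\ell,D}=\sup\{\av F_U:\ U\text{ is an $(\ell,D)$-block}\},\qquad[F]_D=[F]_{1,D}.$$
\end{definition}

The set $B_s$ contains a translate of each $s$-cell, so $|B_s|\ge\ell e^{-D/s^2}$. Hence
\begin{equation}\label{size}
|U|\ge\ell e^{-D}/3\quad\text{for every $(\ell,D)$-block }U .
\end{equation}
Translates and reflections of blocks are blocks. A closed interval of length $\ell$ is an $(\ell,1)$-block, and $[F]_{\ell,D}$ increases with $D$.

We will also use the following fact:
\begin{equation}\label{reg}
\text{if $\psi$ has type $(1,D)$, then $B_{1/2}$ contains a symmetric $(1,CD^3)$-block.}
\end{equation}
Indeed, let $n=\lceil16D\rceil$. We have $|B_{1/4}|\ge e^{-n}$ and $|B_{1/2}|\le1$. So $|B_{\rho+1/(4n)}|\le e|B_\rho|$ for some $\rho=\frac14+\frac j{4n}$ with $0\le j<n$. Then $B_\rho$ is a block for the gauge $4n\psi$, which has type $(1,16n^2D)$.

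\subsection{SUBSTEP 4b: Sifting and almost periodicity}

The next lemma is a form of the density increment of Kelley and Meka \cite{KM,BS}. The second half of its proof is the argument of Croot and Sisask \cite{CS}, with the large exponent used by Sanders \cite{S}.

\begin{lemma}\label{sift}
Let $p\ge2$ be an integer, and let $0\le F\le1$ vanish outside an interval of length $1$. Then
$$\|F*\widetilde F\|_p\le40\,\|F\|_1[F]_{Cp^{12}}+e^{-p}.$$
\end{lemma}

\begin{proof}
The function $c=F*\widetilde F$ is even and vanishes outside $[-1,1]$. We may assume that $\eta=\|c\|_p>e^{-p}$. Let $S=\{c>\eta/10\}$. For $z\in\R^p$ put $F_z(y)=\one_{[-1,1]}(y)\prod_{j=1}^pF(y+z_j)$. Then
$$\int F_z*\widetilde{F_z}(t)\,dz=(2-|t|)\,c(t)^p .$$
Consequently
$$I:=\int\|F_z\|_1^2\,dz\ge\eta^p,\qquad\int\!\!\int_{\R\setminus S}F_z*\widetilde{F_z}\,dt\,dz\le4(\eta/10)^p\le I/25 .$$
The function $F_z$ vanishes unless $z$ lies in a cube of volume $3^p$. So those $z$ with $\|F_z\|_1^2<(\eta/6)^p$ contribute at most $I/4$ to $I$. Since $\frac14\cdot\frac34>\frac1{25}$, there is a $z$ with
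$$\|F_z\|_1^2\ge(\eta/6)^p\quad\text{and}\quad\int_{\R\setminus S}F_z*\widetilde{F_z}\le\tfrac14\|F_z\|_1^2 .$$
Put $q=p^2$. Then $\nu=F_z/\|F_z\|_1$ is a probability density on $[-1,1]$, bounded by $(6e^p)^{p/2}\le e^q$.

Let $v=\one_S*\nu$, $u=v*\widetilde\nu$ and $\psi_0(t)=\|u(\cdot+t)-u\|_\infty$. Then $u(0)\ge3/4$, and $\psi_0$ is continuous, even and subadditive. Since $\|\nu\|_{q/(q-1)}\le e$, H\"older's inequality gives
\begin{equation}\label{hol}
\psi_0(t)\le e\,\|v(\cdot+t)-v\|_q .
\end{equation}

Fix $0<s\le1$. Choose $y_1,\dots,y_n$ independently with density $\nu$, and put $v_y=\frac1n\sum_i\one_S(\cdot-y_i)$. Both $v$ and $v_y$ vanish outside $[-2,2]$. By Hoeffding's inequality, $\mathbb E|v_y(x)-v(x)|^q\le(Cq/n)^{q/2}$ for every $x$. So for $n=\lceil C'q/s^2\rceil$ the set
$$Y=\{y\in[-1,1]^n:\ \|v_y-v\|_q\le s/(4e)\}$$
has probability at least $1/2$. Its Lebesgue measure is therefore at least $e^{-qn}/2$.

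If $Y+(t,\dots,t)$ meets $Y+(t',\dots,t')$, then $\|v(\cdot-t)-v(\cdot-t')\|_q\le s/(2e)$. By \eqref{hol} this implies $\psi_0(t-t')\le s/2$. For $t\in[0,1]$ these translates lie in $[-1,2]^n$. Hence a subset of $[0,1]$ whose points are at mutual $\psi_0$-distance greater than $s/2$ has at most $2(3e^q)^n\le\exp(Cp^4/s^2)$ elements. A maximal such subset gives a partition of $[0,1]$ into at most that many sets of $\psi_0$-diameter at most $s$. Intersecting them with intervals of length $s$, we see that $\psi(t)=\max(\psi_0(t),|t|)$ is a gauge of type $(1,Cp^4)$.

By \eqref{reg} there is a $(1,Cp^{12})$-block $U$ on which $\psi\le1/2$, and hence $u\ge1/4$. As $\frac\eta{10}u\le c*\nu*\widetilde\nu$, we obtain
$$\frac\eta{40}\le\sup_w\av c_{U+w}\le\|F\|_1\sup_w\av F_{U+w}\le\|F\|_1[F]_{Cp^{12}}.\qedhere$$
\end{proof}

\begin{lemma}\label{local}
There is an integer $C_0$ with the following property. Let $D\ge1$ be an integer, let $F$ be as in Lemma \ref{sift}, and let $0\le G\le\one_V$, where $V$ is a $(1,D)$-block. Suppose that $\alpha,\beta\ge e^{-D}$, $[F]_{C_0D^{12}}\le\alpha$ and $[G]_{C_0D^{12}}\le\beta$. Then
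$$\|F*G\|_{3D}\ls\alpha\beta|V| .$$
\end{lemma}

\begin{proof}
Put $p=3D$. We first recall an inequality used in \cite{KM}. For a bounded, compactly supported $H\ge0$ and $z\in\R^{p-1}$, let $\Psi_H(z)=\int H(y)\prod_jH(y+z_j)\,dy$. Then $\|H*G\|_p^p=\int\Psi_H(z)\Psi_G(-z)\,dz$ and $\int\Psi_H^2=\|H*\widetilde H\|_p^p$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{dec}
\|H*G\|_p^2\le\|H*\widetilde H\|_p\,\|G*\widetilde G\|_p .
\end{equation}

We use the gauge of $V$. The function $F*G$ vanishes outside an interval of length $2$. Partition this interval into $\frac12$-cells $P$, at most $2e^{4D}$ in number, and pick $x_P\in P$. On $P$ we have $F*G=F_P*G$, where $F_P$ is the restriction of $F$ to $x_P-(V+B_{1/2})$.

Let $W\subset B_{1/2}$ be the block given by \eqref{reg}. Since $\one_{V+B_{1/2}}\le\one_{V+B_1}*m_W$, we have $\|F_P\|_1\le\alpha|V+B_1|\le3\alpha|V|$. Also $\|G\|_1\le\beta|V|$, and $e^{-p}\le3\min(\alpha,\beta)^2|V|$ by \eqref{size}. Lemma \ref{sift} and \eqref{dec} give $\|F_P*G\|_p\ls\alpha\beta|V|$. Adding the $p$-th powers over $P$ costs the factor $(2e^{4D})^{1/p}\ls1$.
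\end{proof}

\subsection{SUBSTEP 4c: Decomposition into blocks}

Fix an integer $J\ge1$, on which constants may now depend. For $0<\delta\le\frac12$ put $L=\delta^{-1/J}$. The next lemma splits a function into pieces, each carried by a block and not much denser on blocks of higher complexity. Decompositions of a similar kind for graphs appear in \cite{AFKLM}.

\begin{lemma}\label{decomp}
Let $1\le D_0\le\dots\le D_J$. Let $\cS$ be a finite family of intervals, any two nested or disjoint, with a member $R_0$ containing the others. Let $0\le F\le\one_{U_0}$, where $U_0$ is an $(|R_0|,D_0)$-block. Then there are finitely many triples $(j_i,R_i,U_i)$, where $0\le j_i<J$, $R_i\in\cS$ and $U_i$ is an $(|R_i|,D_{j_i})$-block, such that
\begin{equation}\label{mass}
\sum_i\delta L^{j_i}|U_i|\le\delta|U_0|+J\|F\|_1 ,
\end{equation}
and such that for every $Q\in\cS$ there are functions $F_{i,Q}$ with
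$$F\one_Q\le\sum_{i:\,R_i\supset Q}F_{i,Q},\qquad0\le F_{i,Q}\le\one_{U_i\cap Q},\qquad[F_{i,Q}]_{|Q|,D_{j_i+1}}\le\delta L^{j_i+1}.$$
\end{lemma}

\begin{proof}
The only triple of level $0$ is $(0,R_0,U_0)$. For each $1\le j<J$ separately, start with $\Omega=\emptyset$ and go through the intervals $Q\in\cS$ in order of decreasing length. As long as some $(|Q|,D_j)$-block $U$ satisfies
$$\int_{(U\cap Q)\setminus\Omega}F>\delta L^j|U|,$$
record the triple $(j,Q,U)$ and add $U\cap Q$ to $\Omega$. The sets of integration are disjoint. So the procedure stops by \eqref{size}, and \eqref{mass} holds.

Let $\Omega_j(Q)$ be the union of the sets $U_i\cap Q$ with $j_i=j$ and $R_i\supset Q$. By construction $[F\one_{Q\setminus\Omega_j(Q)}]_{|Q|,D_j}\le\delta L^j$ for $1\le j<J$. This is also true for $j=J$, where $\Omega_J(Q)=\emptyset$ and $\delta L^J=1$. Each point of $U_0\cap Q$ lies in $\Omega_j(Q)\setminus\Omega_{j+1}(Q)$ for some $j$. So we can take for $F_{i,Q}$ the restriction of $F$ to $(U_i\cap Q)\setminus\Omega_{j_i+1}(Q)$.
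\end{proof}

We can now remove the assumption on $[G]$ from Lemma \ref{local}.

\begin{lemma}\label{onesided}
There is an integer $k=k(J)\ge1$ with the following property. Let $D\ge\max(2,\log\frac1\delta)$ be an integer, let $\psi$ be a gauge of type $(\ell,D)$, and let $E$ be a compact set of diameter at most $\ell$. Suppose that $0\le F\le\one_E$, $\alpha\ge\delta$ and $[F]_{\ell,D^k}\le\alpha$. Let $0\le G\le1$ vanish outside an interval of length $\ell$. Then
$$F*G\le CL\alpha\,\one_{E+B_1}*(G+\delta)+h,\qquad h\ge0,\quad\|h\|_1\le e^{-3D}\ell^2 .$$
\end{lemma}

\begin{proof}
By scaling, let $\ell=1$. By \eqref{reg} there is a symmetric $(1,D_0)$-block $W\subset B_{1/2}$, where $D_0=CD^3\ge D$ is an integer. Put $D_{j+1}=C_0D_j^{12}$, and choose $k$ so that $D_J\le D^k$ for all $D\ge2$.

Fix $z\in\R$ and apply Lemma \ref{decomp} to $G_z=G\one_{W+z}$, with $U_0=W+z$ and with $\cS$ consisting of one unit interval containing $U_0$. By Lemma \ref{local}, the convolution of $F$ with the $i$-th piece has $L^{3D_{j_i}}$ norm $\ls\alpha\delta L^{j_i+1}|U_i|$. Its support has measure at most $2$, so the same bound holds in $L^{3D}$. By \eqref{mass},
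$$\|F*G_z\|_{3D}\ls L\alpha\big(\delta|W|+\|G_z\|_1\big)=L\alpha|W|\,\big((G+\delta)*m_W\big)(z).$$

The function $F*G_z$ exceeds $e$ times its $L^{3D}$ norm only on a set of measure at most $e^{-3D}$. It is bounded by $\|G_z\|_1$ and vanishes outside $E+W+z$. Hence the positive part $h_z(x)$ of
$$F*G_z(x)-CL\alpha|W|\,\big((G+\delta)*m_W\big)(z)\,\one_{E+W}(x-z)$$
satisfies $\|h_z\|_1\le e^{-3D}\|G_z\|_1$. Now integrate with respect to $dz/|W|$, and use $\int G_z\,dz=|W|G$ and $\one_{E+W}*m_W\le\one_{E+B_1}$.
\end{proof}

\subsection{STEP 5: Putting the scales together\\ SUBSTEP 5a: The maximal function of a block}

Put $\kappa=-\gamma$, so that $0<|\kappa|\le1$ and $0<1+\kappa\le2$.

\begin{lemma}\label{block}
Let $U$ be an $(\ell,D)$-block, and let $B_s$ refer to its gauge. Let $e^{-D}\le\beta\le1$ and $0\le G\le2$. Put $\Gamma=\{x:MG(\kappa x)\le2\beta\}$ and
$$\Phi_t(x)=\frac1t\int_{|w-\kappa x|\le2t}G(w)\,\one_{U+B_{1/3}}\big((1+\kappa)x-w\big)\,dw .$$
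Then
$$\int_\Gamma\ \sup_{n\ge0}\Phi_{2^{-n}\ell}\,dx\ls D^2\beta|U| .$$
\end{lemma}

\begin{proof}
By monotone convergence we may consider only finitely many scales $t=2^{-n}\ell$. Take a $\frac13$-cell $Y\subset[0,\ell)$ with $|Y|\ge\ell e^{-9D}$. Let $\rho(t)$ be the largest density of $Y$ in an interval $[jt,(j+1)t)$. Then
$$e^{-9D}\le\rho(\ell)\le\rho(\ell/2)\le\dots\le1 .$$
So the scales split into $O(D)$ runs $t_1\le t\le t_0$ with $\rho(t_1)\le2\rho(t_0)$. It suffices to prove the bound $CD\beta|U|$ for one run.

Restrict $Y$ to an interval realizing $\rho(t_0)$, and translate this set so that it contains $0$. Let $\nu$ be the normalized Lebesgue measure on the result. It is carried by $B_{1/3}\cap[-t_0,t_0]$, and $\nu(I')\ls t_1/t_0$ for every interval $I'$ of length at most $2t_1$. Put $U^+=U+B_1$. For such $I'$,
\begin{equation}\label{equi}
\begin{split}
|(U+B_{2/3})\cap I'|&\le\int_{I'}\int\one_{U^+}(y+s)\,d\nu(s)\,dy=\int_{U^+}\nu(y-I')\,dy\\
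&\ls\frac{t_1}{t_0}\,\big|U^+\cap(I'+[-t_0,t_0])\big| .
\end{split}
\end{equation}

Let $I_0=[jt_0,(j+1)t_0)$ meet $\Gamma$, and put $H=\kappa I_0+[-2t_0,2t_0]$. Then $|H|\le5t_0$ and $\int_HG\le10\beta t_0$. Partition $H$ into $\frac13$-cells $P$, at most $5e^{9D}$ in number, and pick $w_P\in P$. Divide $I_0$ into intervals $I$ of length $t_1$. For $x\in I$ and $t_1\le t\le t_0$,
$$\Phi_t(x)\le4\sum_P\one_{U+B_{2/3}}\big((1+\kappa)x-w_P\big)\,\inf_{x'\in I}M(G\one_P)(\kappa x').$$
We integrate over $I$, using \eqref{equi} with $I'=(1+\kappa)I-w_P\subset I_0+[-3t_0,3t_0]$, and add over $I$. With $9I_0$ denoting the concentric dilate, this gives
$$\int_{I_0}\max_{t_1\le t\le t_0}\Phi_t\ls\frac{|U^+\cap9I_0|}{t_0}\sum_P\int_{I_0}M(G\one_P)(\kappa x)\,dx .$$
Let $\eta=\beta e^{-9D}$. By the weak type $(1,1)$ inequality, the last integral is at most $\eta t_0+C\log(2/\eta)\int_PG$. So the sum over $P$ is $\ls D\beta t_0$. Finally we add over $I_0$ and use $|U^+|\le3|U|$.
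\end{proof}

\subsection{SUBSTEP 5b: The estimate for a thin family}

\begin{lemma}\label{many}
Let $0\le f,g\le1$ on $\R$, $0<\delta\le\frac12$ and $\delta\le\beta\le1$. Let $\cS\subset\cD$ be $N$-Carleson, where $1\le N\ls\delta^{-14}$. Then, for every $\epsilon>0$,
$$\int_{\{Mg\le\beta\}}\max_{Q\in\cS}A_Q(f,g)\le C_\epsilon\,\delta^{-\epsilon}\beta\Big(\delta+\int_0^1f\Big).$$
\end{lemma}

\begin{proof}
Replacing $N$ by $N+1$, we may assume $[0,1)\in\cS$. Take $J>2/\epsilon$, and put $D_0=2+\lceil\log(N/\delta)\rceil$ and $D_{j+1}=(10D_j)^k$, with $k$ from Lemma \ref{onesided}. Apply Lemma \ref{decomp} to $F=f\one_{[0,1)}$ and $U_0=[0,1]$. Let $\psi_i$ be the gauge of $U_i$.

Put $G(w)=g(w/\kappa)$ and $G_Q=G\one_{\kappa Q}$, where $\kappa Q=\{\kappa y:y\in Q\}$. A change of variables gives, for $x\in Q$,
\begin{equation}\label{conv}
A_Q(f,g)(x)\ls\frac1{|Q|}\sum_{i:\,R_i\supset Q}(F_{i,Q}*G_Q)\big((1+\kappa)x\big).
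\end{equation}

For $Q\subset R_i$, the function $\psi(t)=\max(3\psi_i(t),|t|/|Q|)$ is a gauge of type $(|Q|,10D_{j_i})$. We apply Lemma \ref{onesided} with this gauge, $E=U_i\cap\overline Q$ and $\alpha=\delta L^{j_i+1}$. The set $E+\{\psi\le1\}$ lies in $U_i+\{\psi_i\le1/3\}$, and within distance $2|Q|$ of $x$. Let $\Phi^i_t$ be the function of Lemma \ref{block} for $U_i$ and $G+\delta$. Then the contribution of $i$ to \eqref{conv} is at most
$$CL^2\cdot\delta L^{j_i}\,\Phi^i_{|Q|}(x)+|Q|^{-1}h_{i,Q}\big((1+\kappa)x\big),\qquad\|h_{i,Q}\|_1\le e^{-30D_{j_i}}|Q|^2 .$$

If $Mg(x)\le\beta$, then $M(G+\delta)(\kappa x)\le2\beta$. By Lemma \ref{block}, the maximum over $Q$ of the first term has integral $\ls L^2D_J^2\beta\cdot\delta L^{j_i}|U_i|$ over $\{Mg\le\beta\}$. We add the second terms over all $Q\in\cS$ with $Q\subset R_i$. By \eqref{size}, their total integral is
$$\ls e^{-30D_{j_i}}N|R_i|\ls e^{-29D_0}N|U_i|\le\delta^2|U_i|\le\beta\cdot\delta L^{j_i}|U_i| .$$
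Adding over $i$ and using \eqref{mass}, we get the bound $CL^2D_J^2\beta(\delta+\int_0^1f)$. Here $L^2=\delta^{-2/J}$, and $D_J$ is bounded by a polynomial in $\log(1/\delta)$ depending on $J$. So $L^2D_J^2\le C_\epsilon\delta^{-\epsilon}$.
\end{proof}

\subsection{SUBSTEP 5c: Conclusion of the proof of Theorem \ref{thL}}

Let $\lambda\le\beta\le1$ and $\Gamma=\{Mg\le\beta\}$. We claim that
\begin{equation}\label{claim}
\big|\Gamma\cap\{\sup_QA_Q(f,g)>\lambda/4\}\big|\ls\lambda^{-1-\epsilon}\beta\|f\|_1,
\end{equation}
where $Q$ runs over all dyadic intervals of $\R$. We may assume that $|Q|$ is bounded from below.

Since $A_Q(f,g)\ls\av f_Q$, every relevant $Q$ lies in a maximal dyadic interval $Q_0$ with $\av f_{Q_0}>c\lambda$. Rescale $Q_0$ to $[0,1)$, and apply Lemmas \ref{thin} and \ref{many} with $\delta=c'\lambda$. Here $c'$ is so small that the additive error in Lemma \ref{thin} is at most $\lambda/8$. By Chebyshev's inequality, the part of our set lying in $Q_0$ has measure
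$$\ls\delta|Q_0|+\lambda^{-1-\epsilon}\beta\Big(\delta|Q_0|+\int_{Q_0}f\Big)\ls\lambda^{-1-\epsilon}\beta\int_{Q_0}f .$$
The intervals $Q_0$ are disjoint, and \eqref{claim} follows. It holds equally for every translate of the dyadic grid.

Suppose that the average of radius $t$ defining $M_\gamma(f,g)(x)$ exceeds $\lambda$. If $8t\le|Q|<16t$ and $x\in Q^\circ$, then $A_Q(f,g)(x)>\lambda/4$. Translate the grid by a uniformly distributed element of $[0,2^n)$. Such a $Q$ exists with probability $1/2$ as soon as $2^n\ge16t$. Averaging \eqref{claim}, letting $n\to\infty$ and adding $|\R\setminus\Gamma|$, we obtain
$$|\{M_\gamma(f,g)>\lambda\}|\ls\beta^{-1}\|g\|_1+\lambda^{-1-\epsilon}\beta\|f\|_1 .$$

We may assume that both norms are non-zero. If $\beta=(\lambda\|g\|_1/\|f\|_1)^{1/2}$ lies in $[\lambda,1]$, this choice proves the theorem. Otherwise one of the two norms is less than $\lambda$ times the other. In that case the theorem follows from
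\begin{equation}\label{triv}
|\{M_\gamma(f,g)>\lambda\}|\ls\lambda^{-1}\min(\|f\|_1,\|g\|_1),
\end{equation}
which holds because $M_\gamma(f,g)\le\min(Mf,Mg)$.\qed

\subsection{How to derive Theorems \ref{thM}--\ref{thF} from Theorems \ref{thP} and \ref{thL}}\label{derive}

{\it Proof of Theorem \ref{thM}(ii).} For $r>1$ the result follows from H\"older's inequality and the bounds for $M$. Let $r\le1$, so that $p,q<\infty$. Geometric means of Theorem \ref{thL} and \eqref{triv} give, for sets $F,G$ and $0<\theta<1$,
$$|\{M_\gamma(\one_F,\one_G)>\lambda\}|\ls\lambda^{-\max(\theta,1-\theta)-\epsilon}\,|F|^\theta|G|^{1-\theta}\qquad(0<\lambda<1).$$
The numbers $r/p$ and $r/q=1-r/p$ are both less than $r$. So for small $\eta,\epsilon>0$ we can take $\theta=r/p\pm\eta$ and integrate against $\lambda^{r-1}d\lambda$ over $(0,1)$. If $|F|\le2^{i+1}$ and $|G|\le2^{j+1}$, this yields
$$\|M_\gamma(\one_F,\one_G)\|_r^r\ls2^{ir/p}\,2^{jr/q}\,2^{-\eta|i-j|}.$$

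Let $f^*$ be the decreasing rearrangement of $f$, and put $a_i=f^*(2^i)$ and $F_i=\{a_{i+1}<|f|\le a_i\}$ for $i\in\Z$. Then $|f|\le\sum a_i\one_{F_i}$ a.e., $|F_i|\le2^{i+1}$ and $\sum a_i^p2^i\ls\|f\|_p^p$. Define $b_j$ from $g$ in the same way. Since $r\le1$,
$$\|M_\gamma(f,g)\|_r^r\ls\sum_{i,j}(a_i2^{i/p})^r(b_j2^{j/q})^r\,2^{-\eta|i-j|}\ls\|f\|_p^r\|g\|_q^r,$$
by H\"older's inequality for each fixed value of $i-j$.\qed

\medskip
{\it Proof of Theorem \ref{thF}(ii).} We use Calder\'on's transference \cite{C}. For non-negative sequences $(F_k)$ and $(G_k)$, put $F(y)=F_{\lfloor y\rfloor}$ and $G(y)=G_{\lfloor y\rfloor}$. Let $\lfloor y\rfloor=k$. The $s$ with $\lfloor y+2s\rfloor=k+2n$ form an interval of length $1/2$, on which $\lfloor y+s\rfloor=k+n$. Using the radius $N+1$, we get
\begin{equation}\label{step}
\frac1N\sum_{n=1}^NF_{k+n}G_{k+2n}\le8\,M^*(F,G)(y).
\end{equation}

Take $F_k=|f(T^kx)|$ and $G_k=|g(T^kx)|$ for $0\le k<3N_0$, and $0$ for other $k$. By \eqref{step} and Theorem \ref{thM}(ii),
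$$\sum_{0\le k<N_0}\ \max_{N\le N_0}|\mathcal M_N(f,g)(T^kx)|^r\ls\Big(\sum_kF_k^p\Big)^{r/p}\Big(\sum_kG_k^q\Big)^{r/q}.$$
Integrate in $x$ using H\"older's inequality, divide by $N_0$, and let $N_0\to\infty$. This gives the maximal inequality. It follows that the pairs for which the averages converge a.e.\ form a closed subset of $L^p\times L^q$. By Bourgain's theorem this subset contains $L^\infty\times L^\infty$, which is dense.\qed

\medskip
{\it Proof of part (i) of Theorems \ref{thM}, \ref{thR} and \ref{thF}.} For the tail we use Theorem \ref{thP}(a) and $w(t)=\log\log(e^e+t)$. For the averages we use Theorem \ref{thP}(b) and $w(t)=\log(e+t)$. In both cases $w(F_k),w(G_k)\le\Lambda_n:=Cn\log n$.

Choose $B\subset X$ with $0<\mu(B)<1/(2Nn)$. By ergodicity, $\rho(x)=\min\{k\ge0:T^kx\in B\}$ is finite a.e. Outside a set of measure $1/n$ we have $\rho(x)\ge2N$, and then $\rho(T^tx)=\rho(x)-t$ for $0\le t\le2N$. Consider the random functions
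$$f_n(x)=F_{-\rho(x)},\qquad g_n(x)=G_{-\rho(x)}.$$
By stationarity, Fubini's theorem and Markov's inequality, some realization has the following two properties. First, $\|f_n\|_1,\|g_n\|_1\le4$. Second, $R^*(f_n,g_n)$, respectively $\sup_{N'}\mathcal M_{N'}(f_n,g_n)$, is at least $cn/\log n$ outside a set of measure $12/n$.

Since $a+b<1$, we can choose integers $n_k$ with
$$\sum_k\frac k{n_k}<\infty\qquad\text{and}\qquad4^{-k}\Lambda_{n_k}^{-a-b}\frac{n_k}{\log n_k}\to\infty .$$
Put
$$f=\sup_k2^{-k}\Lambda_{n_k}^{-a}f_{n_k},\qquad g=\sup_k2^{-k}\Lambda_{n_k}^{-b}g_{n_k}.$$
Then $\int f\,w(f)^a\le\sum_k2^{-k}\|f_{n_k}\|_1<\infty$, and similarly $\int g\,w(g)^b<\infty$. By the Borel--Cantelli lemma, the corresponding maximal function of $(f,g)$ is infinite a.e. This proves Theorems \ref{thR}(i) and \ref{thF}(i).

On $\R$ we use the process (b) with $n=n_k$, and put
$$f_{n_k}(y)=F_{\lfloor(2N+2)y\rfloor}\one_{[-k-1,k+1]}(y),\qquad g_{n_k}(y)=G_{\lfloor(2N+2)y\rfloor}\one_{[-k-1,k+1]}(y).$$
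By \eqref{step} and dilation invariance, some realization has $\|f_{n_k}\|_1,\|g_{n_k}\|_1\ls k$ and $M^*(f_{n_k},g_{n_k})\ge cn_k/(8\log n_k)$ on $[-k,k]$ outside a set of measure $Ck/n_k$. The same formulas for $f$ and $g$ now prove Theorem \ref{thM}(i).\qed

\end{document}
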